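\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\conngon}{conn.gon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

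\title[On the gonality of correspondences]{On the gonality of correspondences between very general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A curve that maps onto two given curves carries a distinguished space of quadratic differentials. If the two curves are very general, the pushforward operator annihilates this space. We combine this fact with an interpolation theorem on a ruled surface to show that any curve dominating two very general curves of genera $g_X$ and $g_Y$ has gonality at least $g_Xg_Y/44$. This proves a conjecture of Lazarsfeld and Martin. The argument also applies to the self-correspondences of a single very general curve. It determines, up to a constant factor, the degree of irrationality of a product of two very general curves and that of the symmetric square of a very general curve.
\end{abstract}

\maketitle

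\section{Introduction}
\subsection{Motivation and summary of results}
This paper bounds from below the gonality of a curve that covers two very general curves at once. Recall that the \textit{gonality} $\gon(D)$ of a smooth projective complex curve $D$ is the least degree of a nonconstant map $D\to\PP^1$. Given two curves $X$ and $Y$, of genera $g_X$ and $g_Y$, consider all diagrams of nonconstant maps of curves
\begin{equation}\label{diagram}
X\xleftarrow{\ \ p\ \ }D\xrightarrow{\ \ q\ \ }Y,\qquad a:=\deg p,\quad b:=\deg q.
\end{equation}
The smallest value of $\gon(D)$ that occurs is the \textit{joint covering gonality} $\covgon(X,Y)$, introduced by Lazarsfeld and Martin \cite{LM23}. A fiber product over $\PP^1$ shows that it is at most $\gon(X)\gon(Y)$, which for general curves is about $g_Xg_Y/4$. The evident lower bound $\max\{\gon(X),\gon(Y)\}$ is only linear in the genera. Lazarsfeld and Martin conjectured that there is a constant $c>0$ such that
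$$
\covgon(X,Y)\geq c\,g_Xg_Y
$$
for very general curves of any positive genera \cite[Conjecture C]{LM23}. Our main result confirms this.

\begin{theorem}\label{main}
Let $(X,Y)$ be a very general pair of curves of genera $g_X\geq g_Y\geq 1$. Then every curve $D$ that dominates both $X$ and $Y$ satisfies
\begin{equation}\label{main inequality}
\gon(D)\geq\max\left\{\frac{(g_X-1)(g_Y-5)}{32},\ \frac{g_Xg_Y}{44}\right\}.
\end{equation}
\end{theorem}
\noindent
If the two curves coincide, the diagonal has small gonality. It is the only correspondence that does.

\begin{theorem}\label{square}
Let $X$ be a very general curve of genus $g\geq 8$. An irreducible curve in $X\times X$ that is neither the diagonal nor a fiber of a projection has gonality at least $(g-3)(g-7)/32$.
\end{theorem}
\noindent
Here the gonality of a singular curve is that of its normalization.

These theorems control two birational invariants of a surface $S$. The \textit{degree of irrationality} $\irr(S)$ is the least degree of a dominant rational map $S\dashrightarrow\PP^2$. The \textit{connecting gonality} $\conngon(S)$ is the least gonality of an irreducible curve through two general points of $S$.

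\begin{corollary}\label{irrationality}
For $(X,Y)$ as in Theorem \ref{main},
$$
\frac{(g_X-1)(g_Y-5)}{32}\leq\conngon(X\times Y)\leq\irr(X\times Y)\leq\frac{(g_X+3)(g_Y+3)}{4}.
$$
For $X$ as in Theorem \ref{square}, the symmetric square $X^{(2)}$ satisfies
$$
\frac{(g-3)(g-7)}{64}\leq\conngon\left(X^{(2)}\right)\leq\irr\left(X^{(2)}\right)\leq\frac{(g+3)^2}{4}.
$$
\end{corollary}
\noindent
The lower bounds for these surfaces in \cite{Bas12,CM25} are linear in the genera; see \S2.2. We obtain the order of growth and not the exact value. In particular, the expected equality $\irr(X\times Y)=\gon(X)\gon(Y)$ is not proved here: for large genera our two bounds differ by a factor of about $8$.

The method comes from Filom's work on the Thurston pullback map \cite{Fil22}. He observes that a space of quadratic differentials annihilated by a pushforward operator cannot separate the points of a regular fiber, and he turns this into a bound on the degree of the cover. To state our version of that bound, call \eqref{diagram} a \textit{correspondence} if $(p,q):D\to X\times Y$ is birational onto its image. We treat two types of correspondences, always with $g_X,g_Y\geq 2$:
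\begin{itemize}
\item \textit{type I}: the pair $(X,Y)$ is very general;
\item \textit{type II}: $Y=X$ is very general and $p\neq q$.
\end{itemize}

\begin{theorem}\label{degree bound}
Consider a correspondence of type I or II and a line bundle $M$ on $D$. For $x\in X$, let $V_x$ be the space $H^0(D,M)$ in type I, and the subspace of sections vanishing on $q^{-1}(x)$ in type II. If $V_x$ separates the points of $p^{-1}(x)$ for all but finitely many $x$, then
\begin{equation}\label{degree inequality}
\deg M\geq\tfrac12\,a(g_X-1)+b(g_Y-1).
\end{equation}
\end{theorem}
\noindent
A rational function $t$ on $D$ realizes a general fiber of $p$ as a finite subset of $Y\times\C$. If $t$ has low degree, the next theorem produces a line bundle of low degree that separates this subset. It takes over the role that Cauchy determinants play in \cite{Fil22}.

\begin{theorem}\label{interpolation}
Let $Y$ be a very general curve of genus $g_Y\geq 2$, and let $\beta$ be an integer with $2\leq\beta<g_Y/2+3$. Let $y_1,\dots,y_a$ be distinct points of $Y$, and let $t_1,\dots,t_a$ be complex numbers among which no value occurs more than $\beta$ times. Set $m:=2\lfloor a/(\beta-1)\rfloor$. Then, for a general line bundle $B$ of degree $g_Y-1+\beta$, the evaluation map
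\begin{equation}\label{evaluation}
H^0(Y,B)\otimes\C[t]_{\leq m}\longrightarrow\bigoplus_{i=1}^aB_{y_i},\qquad u\otimes P\longmapsto\big(P(t_i)\,u(y_i)\big)_{i}
\end{equation}
is surjective.
\end{theorem}
\noindent
The points $(y_i,t_i)$ are not assumed to be general. The word ``general'' refers only to $B$, which is chosen after the points.

\subsection{Outline}
In \S2.1 we recall the pushforward operator and its use in \cite{Fil22}. In \S2.2 we collect the facts about gonality that we need and review earlier work. Section 3 opens with a vanishing statement for the pushforward. Theorems \ref{degree bound} and \ref{interpolation} are proved in \S3.1 and \S3.2, and \S3.3 combines them into a single numerical inequality. In \S4 we deduce Theorem \ref{main}, Theorem \ref{square} and Corollary \ref{irrationality} from that inequality.

\subsection{Notation and terminology}
We work over $\C$. Curves are smooth, projective and connected, unless they are given as subvarieties of a surface. A curve, or a pair of curves, is \textit{very general} if its moduli point lies on no proper closed subvariety of $\mathcal{M}_g$, or of $\mathcal{M}_{g_X}\times\mathcal{M}_{g_Y}$, defined over $\Qbar$. This excludes countably many proper subvarieties. A space of sections of a line bundle $M$ \textit{separates} a finite set $Z$ if it surjects onto $\bigoplus_{z\in Z}M_z$.
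\begin{itemize}
\item $g_X$, $K_X$ and $T_X$: the genus, the canonical bundle and the tangent bundle of a curve $X$;
\item $M_z$: the fiber of a line bundle $M$ at a point $z$;
\item $h^i$ and $\chi$: the dimension of $H^i$ and the Euler characteristic $h^0-h^1$;
\item $\langle\cdot\,,\cdot\rangle_X$: the Serre duality pairing on $X$;
\item $\Pic^e(Y)$ and $W^1_e(Y)$: the variety of line bundles of degree $e$ on $Y$, and the locus of those with $h^0\geq 2$;
\item $F[t]_{\leq m}$: the polynomials of degree at most $m$ over a field $F$;
\item $a$ and $b$: the degrees of the maps $p$ and $q$ in \eqref{diagram};
\item $L$: the line bundle $p^*K_X\otimes q^*K_Y$ on $D$.
\end{itemize}

\section{Preliminaries and known results}
We first describe the operator on which the proofs rest, and then what was known about the invariants in question.

\subsection{The pushforward of quadratic differentials}
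Let $p:D\to X$ be a nonconstant map of curves and $\varphi$ a quadratic differential on $D$. Near a regular value of $p$, let $\iota_1,\dots,\iota_a$ be the local inverse branches. The \textit{pushforward} of $\varphi$ is
\begin{equation}\label{pushforward}
p_*\varphi:=\sum_{j=1}^a\iota_j^*\varphi .
\end{equation}
The derivative of $p$ makes $p^*K_X\otimes K_D$ a subsheaf of $K_D^{\otimes2}$. If $\varphi$ is a global section of this subsheaf, then $p_*\varphi$ is holomorphic on $X$. Indeed, over a coordinate disk one can write $\varphi=p^*({\rm d}z)\cdot\omega$ with $\omega$ a holomorphic $1$-form, and $p_*\varphi$ is ${\rm d}z$ times the trace of $\omega$. For such a $\varphi$ and any $\xi\in H^1(X,T_X)$, with pullback $p^*\xi\in H^1(D,p^*T_X)$, we have
\begin{equation}\label{adjunction}
\langle p^*\xi,\varphi\rangle_D=\langle\xi,p_*\varphi\rangle_X .
\end{equation}
Once $\xi$ is represented by a Beltrami differential, this is the change of variables formula.

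Filom \cite[Theorem 1.3]{Fil22} proves that the Thurston pullback map of a marked branched cover $(S^2,A)\to(S^2,B)$ of degree $d$ can have zero derivative at a point only if $|A|\leq d+2$. The coderivative is a pushforward operator. If it vanishes, then \eqref{pushforward} is a nontrivial linear relation among the values of quadratic differentials along a regular fiber, and a Cauchy determinant shows that no such relation exists when $|A|-3\geq d$. We follow the same two steps. In our setting the vanishing is automatic: since $X$ can be deformed while $Y$ stays fixed, a suitable pushforward has to be zero.

\subsection{Gonality and products of curves}
Gonality does not increase along a nonconstant map $p:D\to X$. Indeed, if $t:D\to\PP^1$ has degree $k$, then the images under $p$ of the fibers of $t$ are linearly equivalent divisors of degree $k$, and they are not all equal. Thus
\begin{equation}\label{monotone}
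\gon(X)\leq\gon(D).
\end{equation}
We need the Brill--Noether theorem only for pencils.

\begin{theorem}[\cite{GH80}; see {\cite[Chapter V]{ACGH}}]\label{BN}
A very general curve $Y$ of genus $g$ satisfies $\dim W^1_e(Y)\leq 2e-g-2$ for every $e$, the locus being empty if this number is negative. Its gonality is $\lfloor(g+3)/2\rfloor$.
\end{theorem}

Lazarsfeld and Martin showed that the least \textit{genus} of a curve dominating a very general pair lies between $g_Xg_Y$ and $\frac54g_Xg_Y$, up to linear terms \cite[Theorem B]{LM23}. For the gonality they report that they have no nontrivial lower bound. They do prove that $\covgon(X,Y)=4$ for very general hyperelliptic curves with $g_X\geq2$ and $g_Y\geq 3$ \cite[Theorem D]{LM23}. For the joint covering gonality of hypersurfaces, see \cite[Theorem E]{LM23} and \cite{Hia26}.

Chen and Martin \cite{CM23} proved that $\irr(X\times Y)=\gon(X)\gon(Y)$, under a mild genericity assumption, when the genera are large compared with the gonalities. This forces both curves to be special in moduli. Their survey \cite{CM25} expects the same equality for very general curves of genus at least two, and records lower bounds of the shape $\gon(X)+\gon(Y)$. For the symmetric square of a very general curve of genus $g\geq4$, Bastianelli \cite[Theorem 1.3]{Bas12} proved that $\irr(X^{(2)})\geq g-1$. For further work on symmetric products, see \cite{BP24,IMZ26}.

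The usual source of lower bounds in this subject is the trace of holomorphic forms of top degree, whose vanishing also imposes a linear relation along fibers \cite{LP95,Bas12,BDELU}. That trace is taken along the map whose degree is being bounded. Here we push quadratic differentials forward along $p$ instead, and the map $D\to\PP^1$ serves to separate the points of the fibers of $p$.

\section{The pushforward operator of a correspondence}
Throughout this section, \eqref{diagram} is a correspondence of type I or II. The derivatives of $p$ and $q$ give inclusions of sheaves
$$
L\subset p^*K_X\otimes K_D\subset K_D^{\otimes 2},\qquad L\subset K_D\otimes q^*K_Y\subset K_D^{\otimes 2},
$$
and the two resulting maps $L\to K_D^{\otimes2}$ agree. We therefore regard a section $s\in H^0(D,L)$ as a quadratic differential on $D$. By \S2.1, both $p_*s$ and $q_*s$ are holomorphic.

\begin{proposition}\label{vanishing}
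Let $s\in H^0(D,L)$. In type I we have $p_*s=0$. In type II we have $p_*s=q_*s$.
\end{proposition}

\begin{proof}
The diagram \eqref{diagram} is defined over a finitely generated $\Qbar$-subalgebra $R$ of $\C$. After inverting an element of $R$, we obtain a smooth $\Qbar$-variety $U=\operatorname{Spec}R$ and morphisms
$$
\mathcal{X}\longleftarrow\mathcal{D}\longrightarrow\mathcal{Y}
$$
of smooth projective families of curves over $U$. In type II we take $\mathcal{Y}=\mathcal{X}$. The original diagram is the fiber at the point $o\in U(\C)$ given by the inclusion $R\subset\C$, and this point lies over the generic point of $U$.

Consider the moduli map from $U$ to $\mathcal{M}_{g_X}\times\mathcal{M}_{g_Y}$ in type I, and to $\mathcal{M}_{g_X}$ in type II. The closure of its image is defined over $\Qbar$ and contains a very general point, so the map is dominant. By generic smoothness, applied to the map to the moduli stack, the Kodaira--Spencer map is surjective over a nonempty open subset of $U$. It is therefore surjective at $o$.

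A tangent vector to $U_\C$ at $o$ has Kodaira--Spencer classes $\xi\in H^1(X,T_X)$, $\zeta\in H^1(D,T_D)$ and $\eta\in H^1(Y,T_Y)$. Since $p$ and $q$ deform along with the curves, these classes satisfy
$$
{\rm d}p(\zeta)=p^*\xi\ \text{ in } H^1(D,p^*T_X),\qquad {\rm d}q(\zeta)=q^*\eta\ \text{ in } H^1(D,q^*T_Y).
$$
Viewing $s$ as a section of $p^*K_X\otimes K_D$ and using \eqref{adjunction}, we get
$$
\langle\zeta,s\rangle_D=\langle{\rm d}p(\zeta),s\rangle_D=\langle p^*\xi,s\rangle_D=\langle\xi,p_*s\rangle_X.
$$
The same computation applies to $q$. Hence
$$
\langle\xi,p_*s\rangle_X=\langle\eta,q_*s\rangle_Y.
$$
In type I every pair $(\xi,\eta)=(\xi,0)$ comes from a tangent vector, and in type II every pair $(\xi,\xi)$ does. Serre duality gives the two assertions.
\end{proof}

\begin{remark}
Deforming a map together with a general curve is a classical device. For $D=X$ and $Y=\PP^1$, the argument above becomes the proof of Petri's condition for base point free pencils; see \cite{AC81}. The genus bound in \cite[\S3]{LM23} also comes from deforming the correspondence, following Ein and Voisin.
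\end{remark}

\subsection{Proof of Theorem \ref{degree bound}}
\begin{proof}[Proof of Theorem \ref{degree bound}]
We first show that
\begin{equation}\label{no sections}
H^0\left(D,L\otimes M^{-1}\right)=0.
\end{equation}
Suppose that $s_0$ is a nonzero section. All but finitely many $x\in X$ have the following properties:
\begin{itemize}
\item $V_x$ separates $p^{-1}(x)$;
\item $p^{-1}(x)$ contains no zero of $s_0$ and no critical point of $p$ or $q$;
\item in type II, $x$ is a regular value of $q$.
\end{itemize}
Fix such an $x$. Choose $v\in V_x$ that is nonzero at exactly one point of $p^{-1}(x)$, and put $s:=s_0v\in H^0(D,L)$. The inclusion $L\subset K_D^{\otimes2}$ is an isomorphism along $p^{-1}(x)$. So exactly one summand in the formula \eqref{pushforward} for $p_*s$ is nonzero at $x$, and $(p_*s)(x)\neq0$. In type I this contradicts Proposition \ref{vanishing}. In type II the section $v$ vanishes on the regular fiber $q^{-1}(x)$. Thus $(q_*s)(x)=0$, which contradicts the proposition as well. This proves \eqref{no sections}, and in particular
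\begin{equation}\label{chi1}
\chi\left(L\otimes M^{-1}\right)\leq0.
\end{equation}

Next, the direct image $p_*M$ is a vector bundle of rank $a$ on $X$, whose fiber at a regular value $x$ is $\bigoplus_{w\in p^{-1}(x)}M_w$. By hypothesis, some $a$ global sections form a basis of one such fiber. They define an injection $\OO_X^{\oplus a}\to p_*M$ with torsion cokernel. Therefore
\begin{equation}\label{chi2}
\chi(M)=\chi(p_*M)\geq a\,\chi(\OO_X)=-a(g_X-1).
\end{equation}
Subtract \eqref{chi1} from \eqref{chi2} and apply Riemann--Roch on $D$. The genus of $D$ cancels, and we are left with
$$
2\deg M-\deg L\geq-a(g_X-1).
$$
Since $\deg L=2a(g_X-1)+2b(g_Y-1)$, this is \eqref{degree inequality}.
\end{proof}

\begin{example}\label{fiber product}
The bound \eqref{degree inequality} is close to optimal. Take maps $X\to\PP^1$ and $Y\to\PP^1$ of minimal degree with disjoint sets of critical values, and let $D$ be their fiber product. Then $a=\gon(Y)$ and $b=\gon(X)$. A general line bundle $B$ of degree $g_Y-1+a$ separates any prescribed $a$ points of $Y$, so $M=q^*B$ separates a general fiber of $p$. Its degree is
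$$
a\gon(X)+b(g_Y-1)\leq\tfrac12\,a(g_X+3)+b(g_Y-1).
$$
\end{example}

\subsection{Proof of Theorem \ref{interpolation}}
\begin{proof}[Proof of Theorem \ref{interpolation}]
Put $\ell:=\lfloor a/(\beta-1)\rfloor$, so that $m=2\ell$, and let $Z$ be the set of points $(y_i,t_i)$. Since the $y_i$ are distinct, evaluation on $Z$ gives an exact sequence of sheaves on $Y$,
\begin{equation}\label{kernel}
0\longrightarrow\EE\longrightarrow\OO_Y\otimes\C[t]_{\leq m}\longrightarrow\bigoplus_{i=1}^a\C_{y_i}\longrightarrow0,
\end{equation}
in which $\EE$ is a vector bundle. We impose three conditions on $B\in\Pic^{n}(Y)$, where $n:=g_Y-1+\beta$.
\begin{enumerate}[(a)]
\item For every $\tau\in\C$, we have $H^1\big(Y,B(-\sum_{i:\,t_i=\tau}y_i)\big)=0$. In particular, $H^1(Y,B)=0$ and $h^0(B)=\beta$.
\item $B$ is not a tensor product of two line bundles that both have $h^0\geq2$.
\item $h^0(\EE\otimes B)$ takes its smallest value on $\Pic^n(Y)$.
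\end{enumerate}
Each condition holds on a dense open subset of $\Pic^n(Y)$. For (a), only finitely many divisors occur and each has degree at most $\beta$, while a general line bundle of degree at least $g_Y-1$ has $H^1=0$. For (b), the excluded bundles lie in the images of finitely many products $W^1_e(Y)\times W^1_{n-e}(Y)$. By Theorem \ref{BN}, each of these has dimension at most
$$
2n-2g_Y-4=2\beta-6<g_Y.
$$
For (c), use semicontinuity.

Fix such a $B$. By (a) and \eqref{kernel}, the cokernel of \eqref{evaluation} is $H^1(Y,\EE\otimes B)$. By Serre duality, we must show that every
$$
\rho\in H^0\left(Y,\EE^\vee\otimes K_Y\otimes B^{-1}\right)
$$
is zero.

\smallskip\noindent\textit{Step 1: a description of $\rho$.}
If $z$ is a local coordinate at $y_i$, then $\EE$ is generated near $y_i$ by $z\otimes1$ and the elements $1\otimes P$ with $P(t_i)=0$. So $\rho$ assigns linearly to each $P\in\C[t]_{\leq m}$ a meromorphic section $\rho(P)$ of $K_Y\otimes B^{-1}$. This section has at worst simple poles at the $y_i$, has no other poles, and is regular at $y_i$ if $P(t_i)=0$. Consequently
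\begin{equation}\label{residues}
\Res_{y_i}\rho(P)=P(t_i)\,c_i,\qquad\text{where } c_i:=\Res_{y_i}\rho(1)\in B_{y_i}^{-1}.
\end{equation}
It suffices to prove that all the $c_i$ vanish, because then each $\rho(P)$ lies in $H^0(Y,K_Y\otimes B^{-1})$, which is zero by (a).

Let $F$ be the function field of $Y$. Extend $\rho$ to an $F$-linear map from $F[t]_{\leq m}$ to the meromorphic sections of $K_Y\otimes B^{-1}$. After fixing a nonzero meromorphic section of $B$, we may regard $H^0(Y,B)\otimes\C[t]$ as a subspace of $F[t]$. The elements of $H^0(Y,B)\otimes\C[t]_{\leq m}$ that vanish on $Z$ are the global sections of $\EE\otimes B$. Condition (c) and Lemma \ref{generic} below therefore give
\begin{equation}\label{orthogonality}
\rho(\sigma)=0\quad\text{for every }\sigma\in H^0(Y,B)\otimes\C[t]_{\leq m}\text{ vanishing on }Z.
\end{equation}

\smallskip\noindent\textit{Step 2: two sections of low degree through $Z$.}
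We have $(\beta-1)(\ell+1)>a$. So the elements of $H^0(Y,B)\otimes\C[t]_{\leq\ell}$ vanishing on $Z$ form a space of dimension at least $\beta(\ell+1)-a>\ell+1$. On the other hand, a one-dimensional $\C(t)$-subspace of $H^0(Y,B)\otimes\C(t)$ meets $H^0(Y,B)\otimes\C[t]$ in a free $\C[t]$-module of rank one. The elements of degree at most $\ell$ in such a module form a space of dimension at most $\ell+1$. Hence there exist
$$
\sigma_1,\sigma_2\in H^0(Y,B)\otimes\C[t]_{\leq\ell}
$$
that vanish on $Z$ and are linearly independent over $\C(t)$. For all but finitely many $\tau\in\C$, the sections $\sigma_1(\tau),\sigma_2(\tau)\in H^0(Y,B)$ are then linearly independent over $\C$.

\smallskip\noindent\textit{Step 3: their greatest common divisor has constant coefficients.}
Let $G$ be the monic greatest common divisor of $\sigma_1$ and $\sigma_2$ in $F[t]$, and suppose that $G\notin\C[t]$. Then some monic irreducible factor of $G$ does not lie in $\C[t]$. This factor defines an irreducible curve $\Gamma\subset Y\times\PP^1$ that dominates both $Y$ and $\PP^1$. Viewed as sections of $B\boxtimes\OO_{\PP^1}(\ell)$, both $\sigma_1$ and $\sigma_2$ vanish on $\Gamma$.

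Let $\Gamma_\tau$ be the divisor that $\Gamma$ cuts on $Y\times\{\tau\}$. These divisors are linearly equivalent, because every morphism from $\PP^1$ to a Jacobian is constant. They are not all equal, because $\Gamma$ dominates $Y$. Thus $h^0(\OO_Y(\Gamma_\tau))\geq2$. For general $\tau$, the independent sections $\sigma_1(\tau)$ and $\sigma_2(\tau)$ vanish on $\Gamma_\tau$, so $h^0(B(-\Gamma_\tau))\geq2$ as well. This contradicts (b). Therefore $G\in\C[t]$, and $\deg G\leq\ell$.

\smallskip\noindent\textit{Step 4: the residues vanish.}
The Euclidean algorithm gives $G=A_1\sigma_1+A_2\sigma_2$ with $A_1,A_2\in F[t]_{\leq\ell}$. So $G$ is an $F$-linear combination of the elements $t^j\sigma_1$ and $t^j\sigma_2$ with $0\leq j\leq\ell$. These have degree at most $2\ell=m$ and vanish on $Z$. By \eqref{orthogonality} we get $\rho(G)=0$, and then \eqref{residues} yields
\begin{equation}\label{support}
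G(t_i)\,c_i=0\qquad(1\leq i\leq a).
\end{equation}

Suppose that $c_{i_0}\neq0$, so that $\tau:=t_{i_0}$ is a root of $G$. Let $P$ be the product of the factors $t-\tau'$ over the distinct roots $\tau'\neq\tau$ of $G$; its degree is at most $m$. By (a), there is a section $u\in H^0(Y,B)$ that is nonzero at $y_{i_0}$ and vanishes at every other $y_i$ with $t_i=\tau$. The residue theorem for the meromorphic $1$-form $u\,\rho(P)$ reads
$$
\sum_{i=1}^aP(t_i)\,u(y_i)\,c_i=0.
$$
The terms with $t_i\neq\tau$ vanish by \eqref{support} and the choice of $P$. The terms with $t_i=\tau$ and $i\neq i_0$ vanish by the choice of $u$. The one remaining term is nonzero, a contradiction. So all the $c_i$ vanish, and $\rho=0$.
\end{proof}

We still owe the lemma behind \eqref{orthogonality}. It is the first-order deformation argument of Green and Lazarsfeld \cite{GL87} in the case of a curve.

\begin{lemma}\label{generic}
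Let $\EE$ be a vector bundle on a curve $Y$, and suppose that $B$ minimizes $h^0(\EE\otimes B)$ on $\Pic^n(Y)$. Then the contraction
$$
H^0(Y,\EE\otimes B)\times H^0\left(Y,\EE^\vee\otimes K_Y\otimes B^{-1}\right)\longrightarrow H^0(Y,K_Y),\qquad(\sigma,\rho)\longmapsto\rho(\sigma)
$$
is identically zero.
\end{lemma}

\begin{proof}
By semicontinuity, $h^0(\EE\otimes B')$ is constant for $B'$ near $B$. Apply Grauert's theorem to the twist of $\EE$ by a Poincar\'e bundle on $Y\times\Pic^n(Y)$. It shows that every section $\sigma$ of $\EE\otimes B$ extends over a neighborhood of $B$. In particular, $\sigma$ extends to first order in each direction $v\in H^1(Y,\OO_Y)$. The obstruction to such an extension is the cup product $v\cup\sigma\in H^1(Y,\EE\otimes B)$, which must therefore vanish. Hence
$$
\langle v,\rho(\sigma)\rangle_Y=\langle v\cup\sigma,\rho\rangle_Y=0
$$
for all $v$, and $\rho(\sigma)=0$ by Serre duality.
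\end{proof}

\begin{remark}
It matters that $\deg B$ is close to $g_Y-1$. This part of the degree is absorbed exactly by the term $b(g_Y-1)$ in \eqref{degree inequality}. An adjoint line bundle on $Y\times\PP^1$, of the kind to which vanishing theorems apply, would have degree greater than $2g_Y-2$ along $Y$. The resulting inequality would say nothing when $a(g_X-1)=b(g_Y-1)$.
\end{remark}

\subsection{A corollary of Theorems \ref{degree bound} and \ref{interpolation}}
Set $\varepsilon:=0$ for a correspondence of type I and $\varepsilon:=1$ for one of type II.

\begin{corollary}\label{alternative}
Consider a correspondence of type I or II, and let $t:D\to\PP^1$ be a nonconstant map of degree $k$. For every integer $\beta$ with $2\leq\beta<g_Y/2+3$, either $k>\beta\gon(X)$ or
\begin{equation}\label{key}
\frac{2k}{\beta-1}\geq\frac{g_X-1}{2}-(\beta+\varepsilon)\,\frac{b}{a}.
\end{equation}
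\end{corollary}

\begin{proof}
Assume that $k\leq\beta\gon(X)$. Let $D'$ be the normalization of the image of $(p,t):D\to X\times\PP^1$, and let $e$ be the degree of $D\to D'$. The function $t$ descends to a function of degree $k/e$ on $D'$, and $D'$ dominates $X$. So \eqref{monotone} gives $k/e\geq\gon(X)$, and hence $e\leq\beta$.

Choose a general point $x_0\in X$ and write $p^{-1}(x_0)=\{w_1,\dots,w_a\}$. The points $y_i:=q(w_i)$ are distinct, because $(p,q)$ is birational onto its image. The values $t_i:=t(w_i)$ are finite, and each of them occurs exactly $e$ times. In type II we also have $y_i\neq x_0$ for all $i$, since $p$ and $q$ agree at only finitely many points.

Let $m:=2\lfloor a/(\beta-1)\rfloor$. Theorem \ref{interpolation} provides a line bundle $B_0$ of degree $g_Y-1+\beta$ with $H^1(Y,B_0)=0$ for which \eqref{evaluation} is surjective. Put $B:=B_0$ in type I and $B:=B_0(x_0)$ in type II, and let
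$$
M:=q^*B\otimes t^*\OO_{\PP^1}(m).
$$
For $u\in H^0(Y,B)$ and $P\in\C[t]_{\leq m}$, the product $q^*u\cdot P(t)$ is a section of $M$. We check the hypothesis of Theorem \ref{degree bound}.

In type I, these sections generate the vector bundle $p_*M$ at $x_0$, and hence at all but finitely many points.

In type II, we have $h^0(B)=h^0(B_0)+1$, so some $u_0\in H^0(X,B)$ is nonzero at $x_0$. Identify $H^0(X,B_0)$ with the space of sections of $B$ that vanish at $x_0$. For $u$ in this space and any $x$ with $u_0(x)\neq0$, the section
$$
u^x:=u-\frac{u(x)}{u_0(x)}\,u_0
$$
of $B$ vanishes at $x$, so that $q^*u^x\cdot P(t)\in V_x$. Restricting these sections to the fiber over $x$ defines a morphism of vector bundles
$$
H^0(X,B_0)\otimes\C[t]_{\leq m}\otimes\OO_X\longrightarrow p_*M
$$
over the open set $\{u_0\neq0\}$. It is surjective at $x_0$, because $u^{x_0}=u$ and no $y_i$ equals $x_0$. Hence it is surjective at all but finitely many points.

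In both cases Theorem \ref{degree bound} applies. As $\deg M=b(g_Y-1+\beta+\varepsilon)+mk$, it gives
$$
(\beta+\varepsilon)\,b+mk\geq\tfrac12\,a(g_X-1).
$$
Now use $m\leq2a/(\beta-1)$ and divide by $a$.
\end{proof}

\begin{remark}
The first alternative cannot be dropped from the argument. On the fiber product of Example \ref{fiber product}, the natural map to $\PP^1$ is constant on the fibers of $p$, so it does not help to separate their points.
\end{remark}

\section{Applications to curves on products}
The degrees $a$ and $b$ of a correspondence are unbounded, but \eqref{key} involves only their ratio. We can control that ratio by choosing which projection to call $p$.

\subsection{Products of two very general curves}
\begin{proposition}\label{ordered}
Consider a correspondence of type I with $g_Y\geq6$ and $b(g_Y-1)\leq a(g_X-1)$. Then $\gon(D)\geq(g_X-1)(g_Y-5)/32$.
\end{proposition}

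\begin{proof}
Let $k:=\gon(D)$ and $\beta:=\lfloor(g_Y+3)/4\rfloor$. Then $2\leq\beta<g_Y/2+3$ and $\beta\geq g_Y/4$. If $k>\beta\gon(X)$, then $k>g_Xg_Y/8$ by Theorem \ref{BN}, and we are done. Otherwise \eqref{key} holds with $\varepsilon=0$. Since $b/a\leq(g_X-1)/(g_Y-1)$, it gives
$$
k\geq\frac{g_X-1}{4(g_Y-1)}\,(\beta-1)(g_Y-1-2\beta).
$$
Write $\beta=(g_Y+1)/4+\theta$, where $|\theta|\leq\frac12$. Then
$$
(\beta-1)(g_Y-1-2\beta)=\frac{(g_Y-3)^2}{8}-2\theta^2\geq\frac{(g_Y-1)(g_Y-5)}{8},
$$
and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{monotone}, we may replace $D$ with the normalization of its image in $X\times Y$.

The first bound in \eqref{main inequality} is vacuous for $g_Y\leq5$, so assume $g_X\geq g_Y\geq6$. Proposition \ref{ordered} applies either to the correspondence itself or to the one obtained by exchanging $X$ and $Y$. Thus
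$$
32\gon(D)\geq\min\{(g_X-1)(g_Y-5),\ (g_Y-1)(g_X-5)\}.
$$
The second entry exceeds the first by $4(g_X-g_Y)\geq0$, which proves the first bound.

We turn to the second bound. If $g_Y\leq22$, then $\gon(D)\geq\gon(X)\geq g_X/2\geq g_Xg_Y/44$. If $g_Y\geq23$, then the first bound gives
$$
\gon(D)\geq\frac{22}{23}\cdot\frac{18}{23}\cdot\frac{g_Xg_Y}{32}>\frac{g_Xg_Y}{44}.
$$
This completes the proof.
\end{proof}

\subsection{The square of a very general curve}
\begin{proof}[Proof of Theorem \ref{square}]
The normalization $D$ of the given curve is a correspondence of type II. After exchanging the two factors if necessary, we have $b\leq a$. Let $k:=\gon(D)$ and $\beta:=\lfloor(g+1)/4\rfloor$. Then $2\leq\beta<g/2+3$ and $\beta\geq(g-2)/4$.

If $k>\beta\gon(X)$, then $k>(g-2)(g+2)/8$, which is more than we claim. Otherwise \eqref{key} holds with $\varepsilon=1$. Writing $\beta=(g-1)/4+\theta$ with $|\theta|\leq\frac12$, we obtain
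$$
k\geq\frac{(\beta-1)(g-3-2\beta)}{4}=\frac{(g-5)^2-16\theta^2}{32}\geq\frac{(g-3)(g-7)}{32},
$$
as required.
\end{proof}

\begin{corollary}\label{symmetric}
Let $X$ be a very general curve of genus $g\geq8$. Let $E\subset X^{(2)}$ be an irreducible curve other than the diagonal and the curves $x+X$ with $x\in X$. Then $\gon(E)\geq(g-3)(g-7)/64$.
\end{corollary}

\begin{proof}
Take an irreducible component of the preimage of $E$ in $X\times X$ that dominates $E$. It is neither the diagonal nor a fiber. It has degree at most two over $E$, so its gonality is at most $2\gon(E)$. Now apply Theorem \ref{square}.
\end{proof}

\subsection{Degrees of irrationality}
\begin{proof}[Proof of Corollary \ref{irrationality}]
An irreducible curve through two general points of $X\times Y$ dominates both factors. An irreducible curve through two general points of $X^{(2)}$ is neither the diagonal nor of the form $x+X$. The lower bounds for the connecting gonality therefore follow from Theorem \ref{main} and Corollary \ref{symmetric}.

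The inequality $\conngon(S)\leq\irr(S)$ holds for every surface $S$; see \cite{BDELU}. Indeed, given a dominant rational map $S\dashrightarrow\PP^2$ of degree $k$, the images of two general points span a general line. By Bertini's theorem its strict transform is irreducible. It passes through both points and has gonality at most $k$.

Finally, maps of minimal degree from $X$ and $Y$ to $\PP^1$ induce maps
$$
X\times Y\longrightarrow\PP^1\times\PP^1\qquad\text{and}\qquad X^{(2)}\longrightarrow(\PP^1)^{(2)}\cong\PP^2
$$
of degrees $\gon(X)\gon(Y)$ and $\gon(X)^2$ respectively. Theorem \ref{BN} then gives the upper bounds.
\end{proof}

\end{document}
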